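\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage,hyperref}

\newcommand{\ep}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Stochastic Fusion and the Spin--Wave Expansion to All Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that spin--wave perturbation theory for Heisenberg ferromagnets is asymptotic to all orders, uniformly in the volume, in every dimension $d\geq 2$. The quantum ferromagnet is the stochastic fusion of a symmetric exclusion process. We use this to obtain moment bounds that are uniform in the spin and take the place of reflection positivity. We combine them with an expansion that loses only logarithms in the infrared.

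There are three applications:

1. For the quantum ferromagnet, local rotation invariant observables have complete expansions in $1/(\beta S^2)$ at zero field. The remainders are uniform in the size of the torus and in $\beta S\leq b_0$.

2. At fixed $\beta S$, the free energy has a complete expansion in $1/S$. Its first correction was previously known only as an upper bound, due to Benedikter.

3. Letting $S\to\infty$ shows that periodic perturbation theory gives the true low temperature asymptotics of the two--dimensional classical Heisenberg model, which Patrascioiu and Seiler had questioned. The conclusion extends to all translation invariant Gibbs states of the $O(n)$ models.
\end{abstract}

\tableofcontents

\section{Introduction}
Spin--wave theory computes the correlations of a ferromagnet by expanding around a state in which all spins are parallel. On a fixed finite torus this is a form of Laplace's method. In applications, one lets the volume tend to infinity in each coefficient and takes the resulting series to describe the infinite system. In two dimensions the infinite system is not ordered and individual Feynman diagrams diverge, so this step needs justification.

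For the classical $O(n)$ models, Elitzur \cite{El} conjectured that the divergences cancel in invariant observables, and David \cite{Da} showed this within perturbation theory. Whether the series is asymptotic is a separate question. Bricmont, Fontaine, Lebowitz, Lieb and Spencer \cite{BFLLS} proved that it is in the abelian case $n=2$, and Giuliani and Ott \cite{GO} proved it for all $n$ when $d\geq3$. For $d=2$ and $n\geq3$, Patrascioiu and Seiler \cite{PS} found boundary conditions which change the limiting coefficients, and argued that the standard series may be incorrect; see \cite{NNW} for a response. To our knowledge this case has remained open. We settle it here, as the limiting case of a theorem on the quantum ferromagnet.

Our starting point is Kuan's stochastic fusion \cite{Ku}. It builds a particle system with $m$ particles per site from an exclusion process, by means of a Rogers--Pitman intertwining \cite{RP}. In the symmetric case the fused generator is, up to sign and conjugation, the Hamiltonian of the ferromagnet with spin $S=m/2$. We also fuse the observables. Each spin operator is a multiple of the fusion of an operator on a single site of the exclusion process, where a half--plane property is available. This bounds all multi--time moments by the one--point function, with constants independent of $m$ (Proposition \ref{Mom}). The cited proofs for classical models obtain their moment bounds from reflection positivity, which fails for the quantum ferromagnet \cite{Sp}.

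The moment bounds feed into a general expansion, Theorem \ref{Gen}. As in \cite{BFLLS,GO}, we integrate by parts repeatedly. The new point is to do so only on a \emph{difference} of two fields. Whenever a contraction uses up the difference, reflection through the midpoint of an edge supplies another one. Each step then costs a power of the logarithm of the infrared cutoff, so the cutoff can be any power of the small parameter. No decay of correlations is needed.

We now turn to the models. For a rotation invariant observable $O$ of the quantum ferromagnet on a torus of side $L$, Theorem \ref{Main} gives
$$
\Big|\av{O}_\beta-\sum_{k<N}c_k^L(\beta S)\,(\beta S^2)^{-k}\Big|\leq C(\beta S^2)^{-N}
$$
for all $L$ and all $\beta S\leq b_0$, with coefficients that converge as $L\to\infty$.

For the free energy at fixed $\beta S$, the leading term was found by Conlon and Solovej \cite{CS} in a magnetic field, and by Correggi and Giuliani \cite{CG} at zero field. Benedikter \cite{Be} obtained the $1/S$ correction as an upper bound for $d=2,3$ and large $\beta S$, and left the lower bound as an open problem. Theorem \ref{Free} gives that bound, and all higher orders, for every $\beta S>0$.

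The classical Heisenberg model is the limit $m\to\infty$; see Corollary \ref{Cl}. Theorem \ref{On} treats all $O(n)$ models. There the moment bounds come from reflection positivity instead of fusion.

Several of our tools have earlier sources. The relation between the ferromagnet and random stirring, and the splitting of a spin into spins $1/2$, are classical \cite{To,Na}. The half--plane arguments come from \cite{As,LS,BBL}, and the idea of deducing moment bounds from the location of zeros is Newman's \cite{Ne}. Fixing one spin to remove the zero mode is a standard device of perturbation theory \cite{Ha}. Split spins, pins and stable polynomials also appear in the recent proof of spontaneous magnetization for $d\geq3$ \cite{OA1}. That work, like \cite{CGS,Kl,OA2}, concerns fixed $S$ and large $\beta$, a regime which we do not treat. Finally, exponential decay in the planar classical Heisenberg model is proved in \cite{DHY}. We do not use it.

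Section 2 defines the models and the propagators. Section 3 proves the general expansion. Section 4 carries out the fusion argument and proves the results on Heisenberg models. Section 5 treats the $O(n)$ models.

\section{Background and Notation}

\subsection{The ferromagnet}
Let $d\geq2$, $L\geq3$ and $\T=(\Z/L\Z)^d$. Write $|x|$ for the $\ell^\infty$ distance to the origin, and $[x]=1+|x|$. An edge $e$ has endpoints $e^-$ and $e^+=e^-+\mathbf e_i$. Set $\nabla_ef=f(e^+)-f(e^-)$, and let $\Delta$ be the graph Laplacian. In distances, $e$ stands for $e^-$. The symbol of $-\Delta$ is $\lambda(\xi)=\sum_i2(1-\cos\xi_i)$.

Each site carries spin operators $\bS_x=(S^1_x,S^2_x,S^3_x)$ of spin $S\in\frac12\mathbb N$. The Hamiltonian is
$$
H=\sum_e\big(S^2-\bS_{e^-}\cdot\bS_{e^+}\big)\geq0,
$$
and $\av{\cdot}_\beta$ denotes its Gibbs state. Set
$$
m=2S,\qquad b=\beta S,\qquad \ep=\frac1{\beta S^2}=\frac1{bS},\qquad \ell=\log(1/\ep).
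$$
We fix an arbitrary $b_0$ and assume $b\leq b_0$. Constants may depend on $d$, $b_0$, the observable, and the integers $M,N$ below. They never depend on $L,S,\beta$, the cutoffs, or the field. In proofs, $\ep$ is assumed small in terms of the allowed parameters. We write $X\lesssim Y$ if $|X|\leq C\ell^CY$.

Define
$$
\eta_x=S-S_x^3,\qquad \nu_x=b\eta_x,\qquad \phi_x^\pm=\sqrt\beta\,(S_x^1\pm iS_x^2),\qquad\phi^\pm(f)=\sum_xf(x)\phi^\pm_x .
$$
Thus $S_x^\pm/S=\sqrt\ep\,\phi_x^\pm$ and $S_x^3/S=1-\ep\nu_x$. The spin relations give
\begin{equation}\label{Cas}
\nu_x=\tfrac12\phi_x^-\phi_x^++\tfrac\ep2(\nu_x^2-b\nu_x),\qquad[\phi_x^+,\phi_x^-]=2b(1-\ep\nu_x),\qquad[\nu_x,\phi_x^\pm]=\mp b\phi_x^\pm .
\end{equation}
From $[H,S_x^+]=\sum_{y\sim x}(S_x^3S_y^+-S_y^3S_x^+)$ and its adjoint, we get
\begin{equation}\label{EOM}
[\beta H,\phi^\pm(f)]=\mp b\sum_e\nabla_ef\,J_e^\pm,\qquad J_e^\pm=\nabla_e\phi^\pm+\ep j_e^\pm,\qquad j_e^\pm=\nu_{e^+}\phi^\pm_{e^-}-\nu_{e^-}\phi^\pm_{e^+}.
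\end{equation}

\subsection{Stochastic fusion}\label{Fus}
We recall the symmetric case of the construction in \cite{Ku}. Replace each site $x$ by $m$ slots $(x,1),\ldots,(x,m)$, each holding at most one particle. Let $\mathcal L$ be the generator of the exclusion process that swaps any two slots above neighboring sites at rate $1/2$. The fusion kernel $\Phi$ records the number $\eta_x$ of particles above each site. The fission kernel $\Lambda$ places these particles uniformly among the slots. The \emph{fusion} of a matrix $A$ on slot configurations is $\widehat A=\Lambda A\Phi$.

The product $\Lambda\Phi$ is the identity, and $\Pi=\Phi\Lambda$ is the average over permutations of the slots at each site. By cyclicity of the trace,
\begin{equation}\label{TrF}
\Tr\big(\widehat A_k\cdots\widehat A_1\big)=\Tr\big(A_k\Pi\cdots A_1\Pi\big).
\end{equation}
Since $\Pi$ commutes with $\mathcal L$, the intertwining $\Lambda e^{t\mathcal L}=e^{t\widehat{\mathcal L}}\Lambda$ holds. The fused process is SEP$(m/2)$, with jump rates $\frac12\eta_x(m-\eta_y)$.

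Let $\sigma_x^-$ create, and $\sigma_x^+$ remove, a particle in the single slot $(x,1)$, and put $\tau_x^\pm=2\ep^{-1/2}\sigma_x^\pm$. We conjugate all fused matrices by the diagonal matrix $\prod_x\binom m{\eta_x}^{1/2}$, which changes no trace. Fusion then becomes compression to the symmetric tensors in $(\mathbb C^2)^{\otimes m}$ at each site. Hence
\begin{equation}\label{Dict}
e^{-tH}=\widehat{e^{t\mathcal L}},\qquad\phi_x^\pm=\widehat{\tau_x^\pm},\qquad2\nu_x=\widehat{\tau_x^-\tau_x^+}.
\end{equation}
All of these matrices have nonnegative entries.

\subsection{Words}
We use two states, each given by a pair $(K,P)$.
\begin{itemize}
\item In the \emph{pinned state}, $K=\beta H$ and $P$ is the projection onto $\{\eta_0=0\}$. We set $\mu=0$.
\item In the \emph{field state}, $K=\beta H+\mu\sum_x\nu_x$ with $\mu\geq L^{-2}$, and $P=1$.
\end{itemize}
A \emph{letter} is one of $\phi^+(X),\phi^-(X),\nu(X)$, where $X=(x,t)\in\T\times[0,1]$. Their degrees are $1,1,2$. A \emph{word} is an ordered list $W=A_k\cdots A_1$ of letters with times $t_k\geq\cdots\geq t_1$. Its expectation is
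$$
\av W=\frac{\Tr\big(e^{-(1-t_k)K}A_ke^{-(t_k-t_{k-1})K}\cdots A_1e^{-t_1K}P\big)}{\Tr(e^{-K}P)} .
$$
Products of letters are always arranged by time, and the order of letters with equal times is part of the data. By conservation of particle number, $\av W=0$ unless $W$ has equally many letters $\phi^+$ and $\phi^-$.

In the pinned state, $\phi_0^+P=P\phi_0^-=0$. So $\av W=0$ if $A_1=\phi^+(0,0)$ or $A_k=\phi^-(0,1)$. We call these two the \emph{null letters}. Write $A^g$ for the conjugate of $A$ by the global rotation $g\in SU(2)$. By Schur's lemma,
\begin{equation}\label{Schur}
(m+1)\int P^g\,dg=1 .
\end{equation}
Therefore a rotation invariant operator placed at time $0$ has the same expectation in the pinned state as in $\av\cdot_\beta$.

\subsection{Propagators}
Let $p_s$ be the kernel of $e^{s\Delta}$. We use the standard bounds
$$
|\nabla^kp_s(x)|\leq C_a(1+s)^{-(d+k)/2}\Big(1+\frac{|x|^2}{1+s}\Big)^{-a},\qquad k\leq2,\quad a>0.
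$$
They hold on $\Z^d$, and on $\T$ for $s\leq L^2$. On $\T$, for $s\geq L^2$, one has $|\nabla^k(p_s-L^{-d})|\leq CL^{-d-k}e^{-cs/L^2}$.

We will define a range $R\geq 2$ and functions $G,\omega$ on $\T\times[0,1]$, even in $x$ and supported in $|x|\leq R+1$, such that
\begin{gather}
(b^{-1}\partial_t-\Delta+\mu)G=-\omega,\qquad G(\cdot,0)-G(\cdot,1)=b\,\delta_0,\label{Geq}\\
|G|\leq C\log R,\qquad|\nabla^kG(x,t)|\leq C[x]^{2-d-k}\quad(k=1,2).\label{Gbd}
\end{gather}

In the field state, take $R=L$, $\omega=0$ and
$$
G(\cdot,t)=b\sum_{i\geq0}e^{-\mu b(t+i)}p_{b(t+i)} .
$$
The sum has mesh $b\leq b_0$, so comparison with an integral gives \eqref{Gbd}.

In the pinned state, let $g(x)=\int_0^\infty(p_s(x)-p_s(0))ds$. Let $Q(\cdot,t)$ have Fourier transform $b\,q(t,b\lambda(\xi))$, where
$$
q(t,z)=\frac{e^{-tz}}{1-e^{-z}}-\frac1z .
$$
This function is analytic for $|\mathrm{Im}\,z|<2\pi$, so $|Q(x,t)|\leq Cbe^{-c|x|}$. It satisfies $\partial_tq+zq=-1$ and $q(0,z)-q(1,z)=1$. We allow two kinds of range.
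\begin{itemize}
\item For $R=L$, take $G=g+Q$, with the kernels of $\T$. Then $\omega=L^{-d}$ is constant.
\item For an integer $2\leq R\leq L/4$, use the kernels of $\Z^d$ and take
$$
G=g_R+Q1_{\{|x|\leq R\}},\qquad g_R(x)=\chi(x/R)\big(g(x)-g(R\mathbf e_1)\big).
$$
Here $\chi$ is smooth and even, equals $1$ for $|x|\leq1/2$, and vanishes for $|x|\geq1$.
\end{itemize}
In the second case $\omega=\omega^0+\omega^1$, where $\omega^0=\delta_0+\Delta g_R$ does not depend on time. Since $g$ is harmonic away from $0$,
\begin{equation}\label{Om}
|\omega^0|\leq CR^{-d},\qquad|\nabla\omega^0|\leq CR^{-d-1},\qquad|\omega^1|\leq Ce^{-cR}.
\end{equation}

\section{A general expansion}

\subsection{Integration by parts}
Consider a letter $\phi^+(U)$, with $U=(u,t)$, at a given position in a word. Put $f_U(y,s)=G(u-y,t-s)$ at positions before this letter, and $f_U(y,s)=G(u-y,1+t-s)$ at positions after it. For $\phi^-(U)$, use the time argument $s-t$ after the letter and $1+s-t$ before it. Define $\omega_U$ from $\omega$ in the same way.

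These functions take the same values at the two ends of the word. For such a function $f$, let $f_*$ be this common value at $y=0$ in the pinned state. In the field state let $f_*=0$.

\begin{lemma}\label{IBP}
Suppose that $W$ contains no letter $\nu$, and let $f=f_U$. Then
\begin{align*}
\av{\phi^\pm(U)W}={}&2\sum_Z\big(f(Z)-f_*\big)\av{W_Z}-\ep\int_0^1\sum_e\nabla_ef(\cdot,s)\av{j^\pm_e(s)W}\,ds\\
&+\int_0^1\sum_y\omega_U(y,s)\av{\phi^\pm(y,s)W}\,ds .
\end{align*}
The first sum is over the letters $\phi^\mp(Z)$ of $W$, and $W_Z$ is obtained by replacing that letter with $1-\ep\nu(Z)$.
\end{lemma}
\begin{proof}
Take the upper sign. Let $\Psi(s)$ be the expectation of $W$ with $\phi^+(f(\cdot,s)-f_*)$ inserted at time $s$. The constant $f_*$ is present only when $\mu=0$, and then $\phi^+(1)$ commutes with $K$. So between letters, \eqref{EOM} and \eqref{Geq} give
$$
\Psi'(s)=b\sum_y\omega_U(y,s)\av{\phi^+(y,s)W}-b\ep\sum_e\nabla_ef(\cdot,s)\av{j_e^+(s)W}.
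$$
At a letter $\phi^-(Z)$, the function $\Psi$ jumps by $2b(f(Z)-f_*)\av{W_Z}$, by \eqref{Cas}. At $U$ it jumps by $-b\av{\phi^+(U)W}$, by \eqref{Geq}. At the ends of the word the inserted operator commutes with $P$, by the choice of $f_*$. Hence the increments of $\Psi$ sum to zero. Dividing by $b$ gives the identity. The lower sign follows by taking adjoints, which reverses time.
\end{proof}

We refer to the three kinds of terms as \emph{contractions}, \emph{vertices} and \emph{cutoff terms}.

\subsection{Chains}
Call a function of finitely many sites and edges \emph{odd} if it is translation invariant and changes sign under $z\mapsto-z$. Here edges are mapped as unordered pairs. For example, $(u,e)\mapsto\nabla_eG(u-\cdot,t)$ is odd. Also $j_e^\pm=\sum_{z,z'}\kappa(e,z,z')\nu_z\phi^\pm_{z'}$ with $\kappa$ odd.

Fix $1\leq r\leq R$. In the field state we always take $r=R=L$.

\begin{definition}
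A \emph{chain} with $q\geq0$ links is a sum
$$
\sum_{\bz_0,\ldots,\bz_q}\kappa_0(\bz_0)\prod_{i=1}^q\big(D_i(u_i,v_i,e_i)\,\kappa_i(\bz_i)\big)\ \av W
$$
over tuples $\bz_i$ of sites and edges, called \emph{blocks}, with the following properties.

(i) The types, times and order of the letters of $W$ are fixed. The site of each letter is a specified coordinate of one block. The sites $u_i,v_i$ are coordinates of $\bz_{i-1}$, and the edge $e_i$ is a coordinate of $\bz_i$. One coordinate of $\bz_0$ equals the origin.

(ii) The kernels $\kappa_i$ for $i\geq1$, and the links $D_i$ for $i\geq2$, are odd.

(iii) Define the sizes $\rho_0=r+\diam\bz_0$ and $\rho_i=1+\diam\bz_i$ for $i\geq1$. Then $\kappa_i$ vanishes unless $\rho_i\leq CR$, and
$$
\sum_{\bz_0}\rho_0|\kappa_0|\leq Cr(\log R)^C,\qquad\sum_{\bz_i:\ e_i^-=0}\rho_i|\kappa_i|\leq C(\log R)^C\quad(i\geq1).
$$

(iv) The link $D=D_i$ vanishes unless $|e-u|\leq CR$. With $\rho=\rho_{i-1}$, it satisfies
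\begin{equation}\label{Link}
|D(u,v,e)|\leq\frac{C\rho}{\rho+|e-u|}\big([e-u]^{1-d}+[e-v]^{1-d}\big).
\end{equation}
\end{definition}

The sum of $[y-w]^{-d}$ over any set of $CR^d$ sites $y$ is at most $C\log R$. Moreover, $[y]^{1-d}[y']^{-1}\leq[y]^{-d}+[y']^{-d}$ and $\rho\geq[u-v]$. So \eqref{Link} implies, for every site $w$,
\begin{equation}\label{Sums}
\sum_e|D|\leq C\rho\log R,\qquad\qquad\sum_e|D|\,\frac{\rho+|e-u|}{[e-w]}\leq C\rho\log R .
\end{equation}

\begin{theorem}\label{Gen}
Let $R\leq\ep^{-M}$. Assume that for each fixed $A$,
\begin{equation}\label{Hyp}
\av W\lesssim1\quad\text{for all words of degree at most $A$ with sites in }\{|x|\leq AR\}.
\end{equation}
Then for every chain $\mathcal C$ there are numbers $c_k$, with $|c_k|\leq C_k(\log R)^{C_k}$, such that for every $N$,
$$
\mathcal C-\sum_{k<N}c_k\ep^k\ \lesssim\ r\ep^N+\frac rR\,1_{\{R<L\}} .
$$
Each $c_k$ is a finite sum of time integrals of polynomials in $b$, the values of $G$, and the kernels and links of $\mathcal C$. It has no other dependence on $\ep$. The constants depend on $\mathcal C$ only through $q$, the degree, and the constants in (iii) and (iv).
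\end{theorem}
\begin{proof}
We give a rule which rewrites a chain as a combination of chains and error terms. The \emph{order} of a term is its accumulated power of $\ep$. Time integrals are kept outside the chains, and all bounds are uniform in the times.

\underline{Step 1: removing $\nu$.} If $W$ contains a letter $\nu$, substitute the first identity of \eqref{Cas} for the earliest one. The kernels do not change. In the remaining steps, assume that $W$ contains no $\nu$.

\underline{Step 2: creating a difference in the last block.} Suppose first that $q\geq1$. Let $\bar z=e_q^-+e_q^+-z$ be the reflection through the midpoint of $e_q$. It fixes $e_q$ and changes the sign of $\kappa_q$. If the last block has no letters, the chain therefore vanishes. Otherwise let $z_1,\ldots,z_h$ be the sites of its letters. Suppressing signs, times and the other letters, we may replace $\prod_a\phi(z_a)$ with
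$$
\frac12\Big(\prod_a\phi(z_a)-\prod_a\phi(\bar z_a)\Big)=\frac12\sum_{a=1}^h\phi(\bar z_1)\cdots\phi(\bar z_{a-1})\big(\phi(z_a)-\phi(\bar z_a)\big)\phi(z_{a+1})\cdots\phi(z_h).
$$
Adjoin the $\bar z_a$ to the last block. Its kernel remains odd, and its size grows by a bounded factor. Each summand contains a difference $\phi(U)-\phi(V)$ at equal times, with sites $u,v$ in the last block.

Now suppose that $q=0$. If $W$ is empty, the chain is a number and we stop. Otherwise let $\phi^\pm(U)$ be its earliest letter. In the pinned state, subtract the term with the null letter $\phi^\pm(V)$ in its stead, so that $v=0$. In the field state subtract nothing, and set $v=u$ and $f_V=\omega_V=0$.

In all cases put $f=f_U-f_V$ and $\rho=\rho_q$. We claim that $D=\nabla_ef(\cdot,s)$ satisfies (iv), and that
\begin{equation}\label{fbd}
|f(z,s)|\leq\frac{C\rho\log R}{\rho+|z-u|},\qquad\qquad\sum_y|\omega_U-\omega_V|(y,s)\leq\frac{C\rho}R\,1_{\{R<L\}}.
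\end{equation}
Within distance $4\rho$ of $u$, apply \eqref{Gbd} to $f_U$ and $f_V$ separately. This covers the whole torus when $q=0$ in the field state. At larger distances, sum \eqref{Gbd} along a shortest path from $u$ to $v$. The times of $U$ and $V$ can differ only in the pinned state, where the time dependent part of $G$ decays exponentially. The bound on $\omega$ follows from \eqref{Om}.

\underline{Step 3: integrating by parts.} Apply Lemma \ref{IBP} to $\phi(U)$ and $\phi(V)$, and subtract.

A \emph{vertex} raises the order by one. It appends the link $D_{q+1}=\nabla_ef$ and a new block which carries $j_e$. The new kernel is odd, and the new link is odd if $q\geq1$. So the result is a chain.

A \emph{cutoff term} is an error term. Bound its word by \eqref{Hyp}. By \eqref{Sums}, the links contribute $\rho_0\cdots\rho_{q-1}$ times a power of $\log R$. By \eqref{fbd}, the sum over $y$ contributes $C\rho_q/R$. Thus (iii) shows that the term is $\lesssim(r/R)1_{\{R<L\}}$.

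In a \emph{contraction}, treat $f(Z)$ and $f_*$ separately. Each is a value of $f$ at a coordinate $z$ of some block $\bz_i$, where $i=0$ and $z=0$ for $f_*$. Merge the blocks $i,\ldots,q$ into a single block, with kernel
$$
\kappa=\kappa_i\,\prod_{l=i+1}^q(D_l\kappa_l)\ f(z,\cdot).
$$
If $i\geq1$, the last factor is invariant under translations and reflections of $(u,v,z)$, and it multiplies an odd number of odd factors. So $\kappa$ is odd.

It remains to check (iii). The size of the merged block is at most a constant times
\begin{equation}\label{Size}
\rho_q+\sum_{l=i+1}^q\big(\rho_{l-1}+|e_l-u_l|\big).
\end{equation}
As summation variables, use $\bz_i$, the later blocks up to translation, and the displacements $e_l^--u_l$ for $l>i$. For the first term of \eqref{Size}, use $|f|\leq C\log R$ and sum each displacement with the first bound in \eqref{Sums}.

For the term with index $l$, use $|f|\leq C\rho_q[u-z]^{-1}\log R$. If only the $l$th displacement varies, the blocks $l,\ldots,q$ move rigidly and $z$ stays fixed. Hence $u-z=e_l^--w$ for a fixed $w$. Sum this displacement with the second bound in \eqref{Sums}, and then the others with the first.

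In both cases, what remains is a power of $\log R$ times
$$
\prod_{l=i}^q\sum\rho_l|\kappa_l| .
$$
This proves (iii) for the merged block, including the factor $r$ when $i=0$.

\underline{Step 4: termination.} Repeat these steps on every term of order less than $N$. If Step 1 does not raise the order, it removes a letter $\nu$ and preserves the degree. If Step 3 produces a chain without raising the order, it lowers the degree by two. So the procedure ends after a bounded number of steps.

Apart from cutoff terms, there remain chains of order $N$, and chains with $q=0$ and empty word. By \eqref{Hyp}, \eqref{Sums} and (iii), the former contribute $\lesssim r\ep^N$. Each of the latter equals $\sum\kappa_0$, which is at most $C(\log R)^C$ in absolute value because $\rho_0\geq r$. Let $c_k$ be the total of those of order $k$. The rule does not refer to $N$, so $c_k$ is the same for all $N>k$.
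\end{proof}

\begin{remark}
The assumption $d\geq2$ is used in the first bound of \eqref{fbd}. In one dimension the potential of a dipole does not decay.
\end{remark}

\section{The ferromagnet with spin $m/2$}

\subsection{Moment bounds from stochastic fusion}
The next proposition reduces \eqref{Hyp} to a bound on the one--point function.

\begin{prop}\label{Mom}
In either state, let $W$ be a word of degree $2p$. Suppose that $\av{\nu(X)}\leq V$ at every point $X$ of $W$. Then
$$
0\leq\av W\leq\big(p(4V+2b)\big)^p .
$$
\end{prop}
\begin{proof}
Nonnegativity follows from \eqref{Dict}. We first bound two--point functions. Let $Y=\phi^++\phi^-=2\sqrt\beta S^1$. Apply the rotation that exchanges $S^1$ and $S^3$. Then $Y$ becomes diagonal, while $e^{-tK}$ and $P$ have nonnegative entries. So the $Y(X)$ are real random variables under a probability measure on paths. By \eqref{Cas}, $\av{Y(X)^2}\leq4\av{\nu(X)}+2b$. For points $X,X'$ of $W$, in either order, Cauchy--Schwarz gives
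\begin{equation}\label{Two}
\av{\phi^+(X)\phi^-(X')}\leq\av{Y(X)Y(X')}\leq4V+2b .
\end{equation}

Call a polynomial \emph{stable} if it is zero, or if it has no zeros when all variables have positive real part. Stability is preserved by products, and by limits (Hurwitz's theorem). We recall the Lieb--Sokal lemma \cite{LS}: if $F_0+wF_1$ is stable, with $F_0,F_1$ independent of $w$, then $F_0+\partial_zF_1$ is stable. Indeed, $F_0$ and $F_1$ are stable as limits. If $F_1\neq0$, then $F_0/F_1$ and $\partial_zF_1/F_1$ have nonnegative real part, so their sum vanishes either nowhere or identically. Setting $z=0$ shows that the map
\begin{equation}\label{Con}
a_0+a_1z+a_2w+a_3zw\ \longmapsto\ a_0+a_3
\end{equation}
preserves stability, where the $a_i$ are polynomials in the other variables.

The \emph{symbol} of a matrix $A$ on slot configurations is $\sum A(\zeta,\zeta')z^\zeta w^{\zeta'}$. Products and traces are computed from symbols by repeating \eqref{Con}, so they preserve stability. The following matrices have stable symbols.
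\begin{itemize}
\item A one--slot matrix $\mathrm{diag}(1,a)$ with $a\geq0$ has symbol $1+azw$.
\item The matrix $1+\alpha\sigma^-$ has symbol $z(z^{-1}+w+\alpha)$, which is stable in $(z,w,\alpha)$. The same holds for $1+\alpha\sigma^+$, with $z$ and $w$ exchanged.
\item A swap of two slots with probability $a$ has symbol
$$
(1+z_1w_2)(1+z_2w_2)\big((1-a)T(z_1)+aT(z_2)\big),\qquad T(z)=\frac{1+zw_1}{1+zw_2}.
$$
The image of the right half--plane under $T$ is a disc or a point. It is convex and omits $0$.
\end{itemize}
Limits of products of these include $\Pi$, and matrices whose fusions are $e^{-tK}$ and $P$.

Now write $\av W$ as a trace over slot configurations, using \eqref{TrF} and \eqref{Dict}. We may assume that it has $p$ factors $\tau^+$ and $p$ factors $\tau^-$. Replace each $\tau^\pm$ by $1+\alpha\tau^\pm$. The normalized trace becomes a stable polynomial
$$
1+a_1\alpha^2+\cdots+a_p\alpha^{2p},\qquad a_p\geq\av W .
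$$
Since it is even, its zeros are imaginary. So it equals $\prod_{i=1}^p(1+\gamma_i\alpha^2)$ with $\gamma_i\geq0$, and the inequality of the means gives $a_p\leq(a_1/p)^p$. By \eqref{Dict}, $a_1$ is a sum of $p^2$ terms, each equal to some $2\av{\nu(X)}$ or to a two--point function as in \eqref{Two}. Thus $a_1\leq p^2(4V+2b)$.
\end{proof}

\subsection{Zero magnetic field}
In this subsection $\av\cdot$ is the pinned state, and $V(r)=\max\{\av{\nu(x,t)}:|x|\leq r,\ 0\leq t\leq1\}$.

\begin{lemma}\label{Pre}
(a) For positive integers $k,r$, we have $V(kr)\leq k^2V(r)$. Also $V(1)\leq C\ell$.

(b) For $x\neq0$ and any real function $\theta$ on the edges,
$$
\Big|\int_0^1\sum_e\theta_e\av{J_e^+(s)\phi^-(x,0)}\,ds\Big|\leq C\|\theta\|_2\big(1+\av{\nu(x,0)}\big)^{1/2}.
$$
\end{lemma}
\begin{proof}
(a) Decompose the operators at the origin into irreducible representations of $SU(2)$. Only the spin one component of $P$ contributes to $\av{S^3(X)}$. This component is
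$$
\frac{\Tr PS_0^3}{\Tr(S_0^3)^2}S^3_0=\frac{3S_0^3}{(S+1)(m+1)}.
$$
Since $\av{(S_0^3)^2}_\beta=S(S+1)/3$, it follows that
\begin{equation}\label{WE}
\av{\nu(X)}=\frac{3b}{2(S+1)}\big\langle(S^3(X)-S^3(0,0))^2\big\rangle_\beta .
\end{equation}
The right side is time ordered. It is an expectation over periodic paths of SEP$(m/2)$, whose law is invariant under shifts of space and time. Hence $\av{\nu(X)}^{1/2}$ is subadditive in $X$, which gives the first claim.

The function $t\mapsto\av{S^3(0,t)S^3(0,0)}_\beta$ is convex. Its derivative at $0$ is $-\frac12\av{[S_0^3,[\beta H,S_0^3]]}_\beta\geq-C\beta S^2$. So $\av{\nu(0,t)}\leq Cb^2$.

Let $Z(\beta)=\Tr e^{-\beta H}$. The Berezin--Lieb inequality \cite{Li} states that
$$
Z(\beta)\geq(m+1)^{L^d}\int\exp\Big(-\ep^{-1}\sum_e(1-s_{e^-}\cdot s_{e^+})\Big)\prod_xds_x,
$$
where $ds_x$ is the uniform probability measure on the unit sphere. Restricting each $s_x$ to a fixed cap of radius $\sqrt\ep$ gives $Z(\beta)\geq(c\ep(m+1))^{L^d}$. Also $Z(\beta/2)\leq(m+1)^{L^d}$. By convexity of $\log Z$, we get $\beta\av H_\beta\leq C\ell L^d$. Now \eqref{WE} gives $\av{\nu(\pm\mathbf e_i,0)}\leq b+C\ell$, and subadditivity completes the proof of (a).

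(b) Let $(A,B)=Z(\beta)^{-1}\int_0^1\Tr(e^{-(1-s)K}Ae^{-sK}B)\,ds$ be the Duhamel function. It satisfies the Cauchy--Schwarz inequality, and $(B^*,B)\leq\frac12\av{B^*B+BB^*}_\beta$; see \cite{DLS}. Put
$$
I^a=\frac{\sqrt\beta}S\sum_e\theta_e(\bS_{e^-}\times\bS_{e^+})^a,\qquad\text{so that}\qquad\sum_e\theta_eJ_e^+=I^2-iI^1 .
$$
Define $H_\alpha$ by multiplying $S^+_{e^-}S^-_{e^+}$ in $H$ by $e^{i\alpha\theta_e}$, and its adjoint by $e^{-i\alpha\theta_e}$. The entries of $e^{-\beta H_\alpha}$ are bounded in absolute value by those of $e^{-\beta H}$. So the trace is maximal at $\alpha=0$, and its second derivative there gives $\beta(H_0',H_0')\leq\av{H_0''}_\beta\leq CS^2\|\theta\|_2^2$. This says that $(I^3,I^3)\leq C\|\theta\|_2^2$. By symmetry the same bound holds for $I^1$ and $I^2$.

The quantity to be estimated is $(m+1)(I^2-iI^1,\phi_x^-P)$. Write $(I^2-iI^1)^g=\sum_ah_a(g)I^a$, where $|h_a|^2\leq2$. Averaging over rotations, the quantity equals
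$$
\sum_a(I^a,B_a),\qquad B_a=(m+1)\int h_a(g)(\phi_x^-P)^g\,dg .
$$
The projection $P$ commutes with $\phi_x^\pm$. So \eqref{Schur} and Cauchy--Schwarz give
$$
B_a^*B_a\leq2(m+1)\int(\phi_x^+\phi_x^-P)^g\,dg,
$$
and similarly for $B_aB_a^*$. Hence $(B_a^*,B_a)\leq4\av{\nu(x,0)}+2b$, which proves (b).
\end{proof}

\begin{prop}\label{Apr}
For every $M$ and all small $\ep$, we have $V(r)\leq\ell^6$ for $r\leq\ep^{-M}$. In particular, \eqref{Hyp} holds in the pinned state.
\end{prop}
\begin{proof}
By Lemma \ref{Pre}(a), the bound holds for $r=\lceil\ell^2\rceil$. Suppose that it holds for an integer $r$ with $\ell^2\leq r\leq\min(L,\ep^{-M})$. We prove it for $2r$, with constants that do not depend on $r$.

Take $R=2r$ if $2r\leq L/4$, and $R=L$ otherwise. Then $r\leq R\leq8r$, so $V(AR)\leq64A^2\ell^6$ for every positive integer $A$. By Proposition \ref{Mom}, \eqref{Hyp} holds for this $R$.

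Let $0<|x|\leq2r$ and $U=(x,0)$. In $\av{\phi^-(U)\phi^+(U)}$, subtract the null letter from $\phi^+(U)$ and apply Lemma \ref{IBP}. Let $f$ be the difference of the two test functions. The contraction is $O(\ell)$. If $R=L$ there is no cutoff term, and we set $\theta=0$. Otherwise $\omega^1$ contributes $O(1)$, because $R\geq\ell^2$, and $\omega^0$ contributes the time integral of
\begin{equation}\label{Flow}
\sum_w\omega^0(w)(\phi^+_{w+x}-\phi^+_w)=\sum_e\theta_e\nabla_e\phi^+=\sum_e\theta_e(J_e^+-\ep j_e^+).
\end{equation}
Here $\theta$ is obtained by summing along the translates of a shortest path from $0$ to $x$. It is supported in $|e|\leq CR$ and satisfies $|\theta|\leq CR^{1-d}$, so $\|\theta\|_2\leq C$. By Lemma \ref{Pre}(b), the term with $J^+$ is $O(\ell^3)$. Thus
$$
\av{\phi^-(U)\phi^+(U)}=O(\ell^3)-\ep\int_0^1\sum_e\big(\nabla_ef(\cdot,s)+\theta_e\big)\av{j_e^+(s)\phi^-(U)}\,ds .
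$$
The integrand is a chain with one link, if the parameter $r$ of Section 3 is taken equal to $R$. By Theorem \ref{Gen}, with $M+1$ in place of both $M$ and $N$, it is $\lesssim1$. So the left side is $O(\ell^3)$.

By \eqref{Cas} and \eqref{Hyp}, $\av{\nu(x,0)}\leq C\ell^3$. Subadditivity extends this to all times. Hence $V(2r)\leq C\ell^3\leq\ell^6$ for small $\ep$. The last assertion follows from Lemma \ref{Pre}(a) and Proposition \ref{Mom}.
\end{proof}

An \emph{invariant observable} is a noncommutative polynomial in finitely many of the operators $S_x^a/S$, with fixed coefficients, which is invariant under simultaneous rotations. Its sites are points of $\Z^d$, reduced modulo $L$.

\begin{theorem}\label{Main}
Let $d\geq2$ and $b_0>0$, and let $O$ be an invariant observable. There are continuous functions $c_k^L$ on $[0,b_0]$ with the following properties.

(a) For every $N$ there is a constant $C$ such that, for all $L\geq3$, all $S$, and all $\beta>0$ with $b=\beta S\leq b_0$,
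$$
\Big|\av O_\beta-\sum_{k<N}c_k^L(b)\,\ep^k\Big|\leq C\ep^N .
$$
In particular, the $c_k^L$ are the coefficients of perturbation theory on the fixed torus $\T$.

(b) The limits $c_k=\lim_{L\to\infty}c_k^L$ exist, and $|c_k^L-c_k|\leq C_kL^{-1/2}$ on $[0,b_0]$. Every limit point of $\av O_\beta$ as $L\to\infty$ satisfies the bound in (a), with $c_k$ in place of $c_k^L$.
\end{theorem}
\begin{proof}
By \eqref{Schur}, we may compute in the pinned state. Write $O$ in terms of letters at time $0$, and discard the words of odd degree. Then $\av O_\beta$ is a combination of chains with $q=0$ and $r=1$, with coefficients that are polynomials in $\ep$. For each allowed range $R\leq\ep^{-M}$, Theorem \ref{Gen} and Proposition \ref{Apr} give
\begin{equation}\label{Exp}
\av O_\beta-\sum_{k<N}c_k^{L,R}(b)\,\ep^k\ \lesssim\ \ep^N+R^{-1}1_{\{R<L\}} .
\end{equation}
The coefficients are continuous on $[0,b_0]$, since $Q$ is. They are bounded by $C_k(\log R)^{C_k}$. They do not depend on $L$ once $L\geq C_kR$, because then no chain wraps around the torus. Set $c_k^L=c_k^{L,L}$.

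We now use that $\av O_\beta$ does not depend on $R$. Fix $b>0$ and $k$, and take $N=3k+1$ and $M=2N$. Let $R\leq R'\leq R^2$ be allowed ranges, with $R$ large. Choose a spin $S_1$ with $R^{1/N}\leq bS_1\leq R^{1/N}+b_0$, and put $\ep_1=1/(bS_1)$. Apply \eqref{Exp} to both ranges and to the spins $S_1,2S_1,\ldots,NS_1$, keeping $b$ fixed. This gives
$$
\Big|\sum_{i<N}\big(c_i^{L,R}-c_i^{L,R'}\big)(\ep_1/a)^i\Big|\leq\frac{C(\log R)^C}R,\qquad a=1,\ldots,N.
$$
The Vandermonde matrix $(a^{-i})$ is invertible, so
$$
|c_k^{L,R}-c_k^{L,R'}|\leq C(\log R)^CR^{-1+k/N}\leq C_kR^{-1/2}.
$$
Sum this over a sequence of ranges that doubles until it reaches $\lfloor L/4\rfloor$ and then ends at $L$. For all large $R\leq L/4$ we obtain
\begin{equation}\label{Cau}
|c_k^{L,R}-c_k^L|\leq C_kR^{-1/2}.
\end{equation}
By continuity this also holds at $b=0$. It shows that $c_k^L$ is bounded uniformly in $L$ and $b$. For $L'\geq L$, taking $R$ to be a small multiple of $L$ gives $|c_k^L-c_k^{L'}|\leq C_kL^{-1/2}$.

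To prove (a), use \eqref{Exp} with $N+1$ in place of $N$. Take $R=L$ if $L\leq4\ep^{-2N}$. Otherwise take $R=\lfloor\ep^{-2N}\rfloor$ and apply \eqref{Cau}. In both cases the error is $O(\ep^N)$. If $\ep$ is not small, (a) holds because $O$ and the coefficients are bounded. Letting $L\to\infty$ completes (b).
\end{proof}

\subsection{The free energy}
Let $\mathcal P(S,b)=\lim_{L\to\infty}L^{-d}\log\Tr e^{-(b/S)H}$. The free energy per site is $-\mathcal P/\beta$.

\begin{theorem}\label{Free}
Let $d\geq2$ and fix $b>0$. There are finite numbers $\mathcal P_k(b)$ such that, for every $N$,
$$
\mathcal P(S,b)=\sum_{k<N}\mathcal P_k(b)S^{-k}+O(S^{-N})\qquad\text{as }S\to\infty .
$$
With integrals over $[-\pi,\pi]^d$, the first two are
$$
\mathcal P_0=-\int\log\big(1-e^{-b\lambda(\xi)}\big)\frac{d\xi}{(2\pi)^d},\qquad\mathcal P_1=\frac b{4d}\Big(\int\frac{\lambda(\xi)}{e^{b\lambda(\xi)}-1}\frac{d\xi}{(2\pi)^d}\Big)^2 .
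$$
\end{theorem}
\begin{proof}
Here constants may depend on $b$. Use the field state with $L\leq\ep^{-M}$. In this state $\av{\nu(X)}=\av\nu$ does not depend on $X$. Suppose that $\av\nu\leq\ell^2$. Then \eqref{Hyp} holds by Proposition \ref{Mom}. Theorem \ref{Gen} at order $N+M$, together with its bound on the coefficients, gives
\begin{equation}\label{Nu}
\av\nu-\sum_{k<N}a_k(L,\mu)\ep^k\lesssim\ep^N,\qquad a_0=G(0,1)\leq C\ell .
\end{equation}
In particular $\av\nu\leq C\ell<\ell^2$. Now $\av\nu$ is continuous in $\mu$ and tends to $0$ as $\mu\to\infty$. Therefore $\av\nu<\ell^2$ and \eqref{Nu} hold for all $\mu\geq L^{-2}$.

Let $F(\mu)=L^{-d}\log\Tr e^{-K}$. Each edge term of $\beta H$ has norm at most $4/\ep$, so tiling by boxes of side $L$ gives $|\mathcal P-F(0)|\leq C/(\ep L)$. Also $0\leq-F'=\av\nu\leq2/\ep$. Since $H\geq0$ and $H$ annihilates the empty configuration, $0\leq F(\mu)\leq-\log(1-e^{-b\mu})$. Integrating \eqref{Nu} gives
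$$
\mathcal P-\sum_{k<N}A_k^L\ep^k\lesssim\ep^N+\frac1{\ep L},\qquad A_k^L=\int_{L^{-2}}^{b^{-1}\log L}a_k(L,\mu)\,d\mu .
$$
Since $\mathcal P$ does not depend on $L$, we can repeat the Vandermonde argument for $L\leq L'\leq L^2$, with $\ep_1$ of order $L^{-1/(N+1)}$ and $N=3k+2$. It shows that $A_k^L$ converges to a limit $A_k$ at rate $L^{-1/2}$. Taking $L$ to be a high power of $1/\ep$ proves the expansion, with $\mathcal P_k=b^{-k}A_k$.

It remains to compute $a_0$ and $a_1$. At order zero, \eqref{Cas} and Lemma \ref{IBP} reduce to Wick's rule, with $\nu=\frac12\phi^-\phi^+$ and $\av{\phi^+(U)\phi^-(Z)}=2f_U(Z)$. Put $\gamma=G(0,1)$ and $\gamma'=G(\mathbf e_1,1)$. For $U=(0,0)$, the same two identities give
$$
\av\nu=\gamma\big(1-\ep\av\nu\big)+\frac\ep2\av{\nu^2-b\nu}-\frac\ep2\int_0^1\sum_e\nabla_ef_U(\cdot,s)\av{j_e^+(s)\phi^-(U)}\,ds .
$$
At order zero $\av\nu=\gamma$ and $\av{\nu^2-b\nu}=2\gamma^2$, so the first two corrections cancel. The contractions inside $j_e^+$ replace it with $-(\gamma-\gamma')\nabla_e\phi^+$. Let
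$$
\mathsf n_\xi=\big(e^{b(\lambda(\xi)+\mu)}-1\big)^{-1},\qquad E=L^{-d}\sum_\xi\lambda(\xi)\mathsf n_\xi .
$$
Then $a_0=bL^{-d}\sum_\xi\mathsf n_\xi$ and $\gamma-\gamma'=bE/(2d)$. By Parseval's identity,
$$
a_1=\frac{bE}{2d}\cdot\frac{b^2}{L^d}\sum_\xi\lambda(\xi)\mathsf n_\xi(1+\mathsf n_\xi)=-\frac{b^2}{4d}\,\partial_\mu(E^2) .
$$
Integrating in $\mu$ and letting $L\to\infty$ gives the stated formulas.
\end{proof}

\begin{remark}
The coefficient $\mathcal P_1$ is the one in the upper bound of \cite{Be}, so that bound is sharp.
\end{remark}

\subsection{The classical model as $m\to\infty$}
The $O(n)$ model at temperature $\ep$ has unit spins $s_x\in\mathbb R^n$ and weight $\exp(\ep^{-1}\sum_es_{e^-}\cdot s_{e^+})$. Write $\mathbb E_{L,\ep}$ for its expectation on $\T$. The classical Heisenberg model is the case $n=3$.

\begin{corollary}\label{Cl}
Let $n=3$ and $d\geq2$, and let $O$ be a polynomial in finitely many of the products $s_x\cdot s_y$. For every $N$, uniformly in $L\geq3$ and $\ep>0$,
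$$
\Big|\mathbb E_{L,\ep}O-\sum_{k<N}c_k^L(0)\,\ep^k\Big|\leq C\ep^N .
$$
Hence every infinite volume limit has the asymptotic series $\sum_kc_k(0)\ep^k$, which is the termwise limit of periodic perturbation theory.
\end{corollary}
\begin{proof}
Order the factors of $O$ in any way and replace $s_x$ by $\bS_x/S$. Fix $L$ and $\ep$, and let $S\to\infty$, so that $b\to0$. The normalized trace of a polynomial in the $\bS_x/S$ converges to its integral over the spheres \cite{Li}. Since $\beta H$ stays bounded, expanding the exponential gives $\av O_\beta\to\mathbb E_{L,\ep}O$. Now apply Theorem \ref{Main}, whose constants do not depend on $b$.
\end{proof}

\section{The $O(n)$ models}
The proof of Theorem \ref{Gen} uses the model only through the first identity of \eqref{Cas}, the null letters, Lemma \ref{IBP} and the bound \eqref{Hyp}. All of these have analogues for every $n$.

\begin{theorem}\label{On}
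Let $n\geq2$ and $d\geq2$, and let $O$ be a polynomial in finitely many of the products $s_x\cdot s_y$.

(a) There are coefficients $c_k^L$, converging to limits $c_k$ along even $L$, such that for every $N$,
$$
\Big|\mathbb E_{L,\ep}O-\sum_{k<N}c_k^L\ep^k\Big|\leq C\ep^N
$$
uniformly in even $L\geq4$ and in $\ep>0$.

(b) For every $N$ there is a constant $C$ such that $|\mathbb EO-\sum_{k<N}c_k\ep^k|\leq C\ep^N$, for all $\ep>0$ and every translation invariant Gibbs state $\mathbb E$ on $\Z^d$ at temperature $\ep$.
\end{theorem}
\begin{proof}
In (b) we may average the state over $O(n)$. In both parts, let $\av\cdot$ be the state conditioned on $s_0=(0,\ldots,0,1)$. This does not change the expectation of an invariant function. Write $s_x=(\sqrt\ep\,\phi_x,1-\ep\nu_x)$, with $\phi_x\in\mathbb R^{n-1}$. Then
$$
\phi_0=0,\qquad\nu_x=\tfrac12|\phi_x|^2+\tfrac\ep2\nu_x^2=\frac{|s_x-s_0|^2}{2\ep}.
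$$

Integrate by parts with the vector field $\sqrt\ep\sum_x(f(x)-f(0))(s_x^n\partial_{s_x^a}-s_x^a\partial_{s_x^n})$, for $a<n$. In infinite volume, with $f$ finitely supported, this is justified by the DLR equations and rotation invariance. The field does not move $s_0$, so the identity survives the conditioning. For a monomial $W$ in the $\phi$'s, it reads
$$
\sum_e\nabla_ef\,\av{(\nabla_e\phi^a+\ep j_e^a)W}=\sum_z\big(f(z)-f(0)\big)\av{(1-\ep\nu_z)\,\partial W/\partial\phi_z^a},
$$
with $j^a_e$ as in \eqref{EOM}. Take $f=g_R(u-\cdot)$, or $f=g(u-\cdot)$ when $R=L$. This gives Lemma \ref{IBP} with $Q=0$, except that contractions pair equal components and carry the factor $1$ instead of $2$.

Next we check \eqref{Hyp}. On even tori, Gaussian domination \cite{FSS} states that
$$
\mathbb E_{L,\ep}\exp\Big(\sum_e\vartheta_e\nabla_es^a\Big)\leq\exp\big(\ep\|\vartheta\|_2^2/2\big)
$$
for every real $\vartheta$ and every component $a$. There is a unit flow from $0$ to $x$, supported within distance $C|x|$, with energy at most $C\log(2+|x|)$. For example, take $\nabla(g_R(x-\cdot)-g_R)+\theta$ on $\Z^d$, with $R=2|x|$ and $\theta$ as in \eqref{Flow}, and project it to $\T$. Hence the variables
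$$
F=\exp\Big(\pm\frac{s_x^a-s_0^a}{\sqrt{\ep\log(2+|x|)}}\Big)
$$
satisfy $\mathbb E_{L,\ep}F\leq\Theta$, for a constant $\Theta$.

To obtain the same bound in (b), let $F_1,\ldots,F_h$ be translates of $F$ inside a box of side $L$, spaced so that their flows are disjoint. For fixed $x$ we can take $h$ proportional to $L^d$. Gaussian domination bounds the expectation of a product of any $i$ of them by $\Theta^i$. So for $\alpha>0$,
$$
\mathbb E_{L,\ep}\prod_{i=1}^h(1+\alpha F_i)\leq(1+\alpha\Theta)^h .
$$
By the DLR equations, the restriction of $\mathbb E$ to the box has density at most $e^{CL^{d-1}/\ep}$ with respect to $\mathbb E_{L,\ep}$. Apply Jensen's inequality and translation invariance, and let $L\to\infty$. This gives $\mathbb E\log(1+\alpha F)\leq\log(1+\alpha\Theta)$. Letting $\alpha\to0$ yields $\mathbb EF\leq\Theta$.

In both cases it follows that $\av{\nu_x^p}\leq C_p\log^p(2+|x|)$. Since $|\phi_x|^2\leq2\nu_x$, H\"older's inequality gives \eqref{Hyp}.

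Thus Theorem \ref{Gen} applies, and the proof of Theorem \ref{Main} gives \eqref{Exp}, \eqref{Cau} and part (a). On $\Z^d$ the same expansion gives \eqref{Exp} with $L=\infty$. Its coefficients equal $c_k^{L,R}$ for large $L$, so by \eqref{Cau} they are within $C_kR^{-1/2}$ of $c_k$. Using order $N+1$ and $R=\lfloor\ep^{-2N}\rfloor$ proves (b).
\end{proof}

For the quantum model we have assumed that $\beta S$ is bounded. Proposition \ref{Mom} does not need this. At fixed spin, however, repeated collisions of a few particles carry no small factor, and they would have to be summed before expanding.

\textbf{Question:} At fixed $S$, does the free energy have an asymptotic expansion to all orders in powers of $\beta^{-1/2}$ and $\log\beta$?

\end{document}
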